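# Transcendental Julia sets of dimension one without wandering domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a transcendental entire function with no wandering domains whose Julia set has Hausdorff dimension one. The closure of this Julia set in the sphere is connected, and the Julia set can be made null for any prescribed gauge function $h(t)=o(t)$. This is optimal: in the absence of multiply connected wandering domains, the Julia set never has $\sigma$-finite length and always has packing dimension two. We deduce that the escaping set of every transcendental entire function has packing dimension two, answering a question of Bergweiler and Rempe.

## 1. Introduction

Let $f$ be a transcendental entire function. We write $J(f)$ for its Julia set, $I(f)$ for its escaping set, and $A(f)\subset I(f)$ for its fast escaping set (defined in Section 6). "Length" means one-dimensional Hausdorff measure.

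### Previous results

Baker [Ba1] proved that $J(f)$ contains a nondegenerate continuum, so $\dim_H J(f)\ge1$. Stallard proved that the inequality is strict in the Eremenko–Lyubich class $\mathcal B$ [St1], and that all values in $(1,2]$ occur there [St2].

Bishop [Bi] constructed the first function with $\dim_H J(f)=1$. Its Julia set has packing dimension one and finite spherical length. Further examples are due to Zhang [Zh] and to Burkart and Lazebnik [BL]. In [BL], the Julia set consists of countably many $C^1$ curves and a set of dimension less than one. Burkart [Bu] obtained packing dimensions strictly between one and two.

The examples in [Bi, Zh, BL, Bu] all rely on multiply connected Fatou components. Such components are always wandering domains [Ba2], and they disconnect $J(f)\cup\{\infty\}$. It is natural to ask whether a small Julia set must arise in this way. For rational maps, a connected Julia set has dimension greater than one unless it is a circle or a circular arc. This is due to Zdunik [Zd] for polynomials and to Gao and Xu [GX] in general.

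For entire functions without multiply connected Fatou components, the smallest Hausdorff dimensions previously obtained were, to our knowledge, Stallard's values $1+\varepsilon$. For packing dimension the best result was that of Bergweiler [Be2], extending Rippon and Stallard [RS1]. It states that such a function has $\dim_P(I(f)\cap J(f))=2$ provided that
$$\liminf_{r\to\infty}\frac{\log\log M(r,f)}{\log\log r}=\infty,$$
where $M(r,f)$ is the maximum modulus. Bergweiler and Rempe [BR, §9] ask whether $\dim_P I(f)=2$ for every transcendental entire function.

### New results

A *gauge function* is a continuous increasing function $h:[0,\infty)\to[0,\infty)$ with $h(0)=0$. We write $\mathcal H^h$ for the corresponding Hausdorff measure.

**Theorem A.** *Let $h$ be a gauge function with $h(t)/t\to0$ as $t\to0$. There is a transcendental entire function $f$ such that:*

1. *$\mathcal H^h(J(f))=0$ and $\dim_H J(f)=1$;*
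2. *$f$ has an invariant Baker domain into which every Fatou component is eventually mapped.*

*In particular, $f$ has no wandering domains, and $J(f)\cup\{\infty\}$ is connected.*

**Theorem B.** *Let $f$ be a transcendental entire function without multiply connected Fatou components, and let $V$ be an open set meeting $J(f)$. Then:*

1. *$J(f)\cap V$ does not have $\sigma$-finite length;*
2. *$\dim_P(A(f)\cap J(f)\cap V)=2$.*

**Corollary C.**

1. *Every transcendental entire function satisfies $\dim_P A(f)=\dim_P I(f)=2$.*
2. *If $J(f)$ has $\sigma$-finite length, or if $\dim_P J(f)<2$, then $f$ has a multiply connected wandering domain.*
3. *Among functions without multiply connected Fatou components, the set of pairs $(\dim_H J(f),\dim_P J(f))$ is exactly $[1,2]\times\{2\}$.*

Part 1 follows because multiply connected Fatou components are open subsets of $A(f)$ [RS2, §4]. Part 2 is immediate from Theorem B. Part 3 also uses [St2] and the fact that functions in $\mathcal B$ have only simply connected Fatou components [EL2].

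### Method

The function in Theorem A is a limit of rational maps whose pole is pushed to infinity along a chain of discs. Outside the discs it is close to $\lambda z$. Inside each disc it is close to a constant lying in the Baker domain. The transitions take place in very thin annuli.

The difficulty is that Runge approximation gives no control in these annuli. We regain control by adding a high power of an auxiliary function. We also choose each new annulus by an averaging argument, so that every approximating map has a Julia set of zero length.

Approximation theory was introduced into transcendental dynamics in [EL1]. High powers are used to place Julia sets near prescribed curves in [Bi] and [LY]. Preimages are counted in weighted metrics in [MU]. The proof of Theorem B(2) uses the logarithmic derivative, as in [Be2], but applies it to high iterates on a fixed disc.

We write $dm$ for area measure and $D(a,r)$ for an open disc. For standard facts about iteration see [Be1].

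## 2. Three lemmas

In Sections 2–4 we fix
$$L=10^{20},\qquad \lambda=L^2,\qquad \langle z\rangle=\max(1,|z|).$$
By enlarging $h$ we may assume that $h(t)\ge t/\log(e+1/t)$. Then $\mathcal H^h$-null sets have Hausdorff dimension at most one.

Let $\mathcal H^h_\infty(X)$ be the infimum of $\sum h(\operatorname{diam}U_i)$ over countable open covers of $X$. It has the same null sets as $\mathcal H^h$. Since $h(t)=o(t)$, these include all sets of $\sigma$-finite length.

### Counting preimages

Let $F$ be a nonconstant rational map with $F(\infty)=\infty$. A *step* is a pair $z\to F(z)$ of finite points. It is *long* if $|F(z)|\ge L\langle z\rangle$, and *short* otherwise. A *chain* is a sequence of steps $z_0\to\dots\to z_n$, where $n\ge0$. Its *weight* is
$$\frac{\langle z_0\rangle^{-1/2}}{|(F^n)'(z_0)|}\in(0,\infty].$$

Let $\omega_F(w)$ be the total weight of the chains that end at $w$ and have only long steps. Then
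$$\omega_F(w)=\langle w\rangle^{-1/2}+\sum_{z\to w\text{ long}}\frac{\omega_F(z)}{|F'(z)|}.\tag{1}$$
Such chains have at most $\log\langle w\rangle/\log L$ steps. Hence $\omega_F(w)=\langle w\rangle^{-1/2}$ for $|w|<L$, and $\omega_F$ is infinite at only finitely many points of any bounded set.

In the next two lemmas, convergence of maps is in the spherical metric.

**Lemma 1.** *Let $F_i$ and $F$ be such rational maps, and let $w_i\to w$ with $|w_i|\le R$.*

*(a) If $F_i\to F$ uniformly near $\overline D(0,R/L)$, then $\limsup\omega_{F_i}(w_i)\le\omega_F(w)$. In particular, $\omega_F$ is upper semicontinuous.*

*(b) If $F_i\to F$ uniformly near a compact set $Y\subset\mathbb C$, and $\varphi>0$ is continuous, then*
$$\limsup_{i\to\infty}\sum_{z\in Y,\ F_i(z)=w_i}\frac{\varphi(z)}{|F_i'(z)|}\le\sum_{z\in Y,\ F(z)=w}\frac{\varphi(z)}{|F'(z)|}.$$

*Proof.* In (a) we may assume $\omega_F(w)<\infty$. The chains counted by $\omega_{F_i}(w_i)$ have boundedly many steps, and all their points except the last lie in $\overline D(0,R/L)$. Being long is a closed condition, so they accumulate only at chains counted by $\omega_F(w)$. We have $F'\ne0$ at every step of these. Thus for large $i$ at most one $F_i$-chain ending at $w_i$ is close to each of them, and the weights converge. The proof of (b) is the same. ∎

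### Orbits that reach a thin set

Let $G,N\subset\mathbb C$ be compact, and let $F:G\to\widehat{\mathbb C}$ be continuous. Let $Z(F,G,N)$ be the set of $z$ satisfying one of the following:

- $F^n(z)\in G$ for all $n\ge0$;
- for some $n\ge0$, we have $F^n(z)\in N$ and $F^l(z)\in G$ for $0\le l<n$.

**Lemma 2.** *Suppose that $F_i\to F$ uniformly on $G$, and that the compact sets $N^{(i)}$ decrease to $N$. Then*
$$\limsup_{i\to\infty}\mathcal H^h_\infty(Z(F_i,G,N^{(i)}))\le\mathcal H^h_\infty(Z(F,G,N)).$$

*Proof.* If $z\notin Z(F,G,N)$, there is an $n$ such that $F^l(z)\in G\setminus N$ for $l<n$ and $F^n(z)\notin G\cup N$. Suppose that points $z_i\in Z(F_i,G,N^{(i)})$ tend to $z$. By induction on $l\le n$, the points $F_i^l(z_i)$ are defined for large $i$, tend to $F^l(z)$, and lie outside $N^{(i)}$. Hence they lie in $G$. For $l=n$ this is impossible.

The sets in question are uniformly bounded. So every open set containing $Z(F,G,N)$ contains $Z(F_i,G,N^{(i)})$ for large $i$. ∎

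### Adding a high power

Throughout, $g^\nu$ denotes a power of $g$, not an iterate.

**Lemma 3.** *Let $g$ and $P$ be rational functions with no finite pole other than $p$. Assume that $g(p)=\infty$, that $|g(\infty)|<1$, and that $\Gamma=\{|g|=1\}$ contains no critical point of $g$. Put $E=\{|g|\le1\}$ and $F_\nu=P+g^\nu$. Let $Y\subset\mathbb C$ be compact, and let $\varphi>0$ be continuous on $\mathbb C$.*

*(a) If $|P|>R$ on $Y\cap E$, then*
$$\limsup_{\nu\to\infty}\ \sup_{|w|\le R}\ \sum_{z\in Y,\ F_\nu(z)=w}\frac{\varphi(z)}{|F_\nu'(z)|}\le\frac1{2\pi}\int_{\Gamma\cap Y}\frac{\varphi\,|dz|}{|P|-R}.$$

*(b) For $a>0$ put*
$$\psi(w)=(a+|w|)^{-5/4},\qquad \Psi(c)=\frac1{2\pi}\int_{\mathbb C}\frac{\psi(w)}{|w-c|}\,dm(w).$$
*Then $\Psi\le4a^{-1/4}$, $\Psi(c)\to0$ as $c\to\infty$, and*
$$\limsup_{\nu\to\infty}\int_Y\varphi|F_\nu'|\psi(F_\nu)\,dm\le\int_{Y\cap E}\varphi|P'|\psi(P)\,dm+\int_\Gamma\varphi\,\Psi(P)\,|dz|.$$

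*Proof.* On $Y\cap\{|g|\ge1\}$, the functions $|P|$, $|P'|$ and $|g'|$ are bounded by a constant times a fixed power of $|g|$. So for each $\eta>0$ and all large $\nu$,
$$|F_\nu|\ge|g|^\nu/2\quad\text{on }Y\cap\{|g|\ge e^\eta\}.\tag{2}$$
On $Y\cap\{|g|\le e^{-\eta}\}$ we have $F_\nu\to P$ uniformly. Near $\Gamma$ we use the local conformal coordinate $u=x+iy=\log g$.

(a) By these observations, the solutions $z\in Y$ of $F_\nu(z)=w$ tend to $\Gamma\cap Y$, uniformly for $|w|\le R$. At a solution,
$$|F_\nu'|=\Big|P'+\nu\frac{g'}g(w-P)\Big|\ge(1-o(1))\,\nu\,\Big|\frac{g'}g\Big|\,(|P|-R).\tag{3}$$

Cover a small neighbourhood of $\Gamma\cap Y$ in $\Gamma$ by finitely many short closed arcs $\sigma$ with disjoint interiors, on which $|P|>R$. In a thin $u$-rectangle over $\sigma$, the equation reads
$$u-\nu^{-1}\log(w-P)\in(2\pi i/\nu)\mathbb Z.$$
The derivative of the left side is $1+O(1/\nu)$, so the left side is injective on the rectangle. Hence the rectangle contains at most
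$$\frac{\nu}{2\pi}\int_\sigma|g'/g|\,|dz|+O(1)$$
solutions, uniformly in $w$. Combine this with (3) and let $\nu\to\infty$. Then refine the arcs and shrink the neighbourhood. This proves (a).

(b) Both $\psi(w)$ and $1/|w|$ are radially decreasing. The rearrangement inequality therefore gives $\Psi(c)\le\Psi(0)=4a^{-1/4}$. From $\psi(w)\le|w|^{-5/4}$ and scaling we get $\Psi(c)=O(|c|^{-1/4})$.

Now use $|F_\nu'|\le|P'|+\nu|g|^{\nu-1}|g'|$. By (2) and dominated convergence, the contribution of $|P'|$ tends to the first integral on the right.

The other integrand tends to zero uniformly on the part of $Y$ outside a thin collar $\{|x|\le\eta\}$ of $\Gamma$. With $s=\nu x$, its integral over the whole collar is
$$\int_{-\nu\eta}^{\nu\eta}e^s\int\varphi\,\Big|\frac{dz}{du}\Big|\,\psi(P+e^{s+i\nu y})\,dy\,ds.$$
Here $y$ parametrises the components of $\Gamma$, and $\varphi$, $P$ and $dz/du$ are evaluated at $u=s/\nu+iy$. For fixed $s$, the rapid oscillation of $e^{i\nu y}$ makes the inner integral converge to
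$$\int_\Gamma\varphi\cdot\frac1{2\pi}\int_0^{2\pi}\psi(P+e^{s+i\theta})\,d\theta\,|dz|.$$
The integrand in $s$ is bounded by $C\min(e^s,e^{-s/4})$. Dominated convergence and polar coordinates centred at $P$ give the limit $\int_\Gamma\varphi\,\Psi(P)\,|dz|$. ∎

## 3. The approximating rational maps

### Geometry

For $j\ge1$ put $d_j(z)=|z+2^j|$. We shall choose numbers
$$t_j\in[0.4\cdot2^j,\ 0.5\cdot2^j],\qquad\delta_j\in(0,0.01),$$
and positive continuous functions $\varphi_j$ on $\mathbb C$. Define
$$B_j=\{d_j<t_j+\delta_j\},\qquad Q_j=\{d_j\le t_j-\delta_j\},\qquad N_j=\{|d_j-t_j|\le\delta_j\},$$
$$Y_j=\{0.4\cdot2^j\le d_j\le0.5\cdot2^j\},\qquad G_j=\overline D(0,0.8\cdot2^j)\setminus B_j.$$
Then
$$\overline{B_j}=Q_j\cup N_j\subset\{\operatorname{Re}z<0,\ \ 0.49\cdot2^j<|z|<1.51\cdot2^j\}.\tag{4}$$
In particular, only consecutive discs can meet.

For $0\le k\le\infty$ let $S^k=\mathbb C\setminus\bigcup_{j\le k}B_j$. For $j<k$ let
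$$Q_j^k=Q_j\setminus B_{j+1},\qquad N_j^k=N_j\setminus B_{j+1}.$$
For finite $k\ge1$ also let $Q_k^k=Q_k$ and $N_k^k=N_k$. The sets $S^k$, $Q_j^k$ and $N_j^k$, for $j\le k$, cover $\mathbb C$.

For a function $u$ holomorphic near $X\subset\mathbb C$, write
$$\|u\|_X=\sup_X|u|+\sup_X|u'|+\sup_{z,z'\in X,\ z\ne z'}\frac{\langle z\rangle\,|u(z)-u(z')|}{|z-z'|}.$$

### Admissible maps

A rational map $F$ is *$k$-admissible*, for the data $(t_j,\delta_j,\varphi_j)_{j\le k}$, if it satisfies the following conditions. Conditions (P2)–(P6) are required for each $1\le j\le k$.

**(P1)** The function $F-\lambda z$ is finite at $\infty$, its poles lie in $\{d_{k+1}<0.35\cdot2^{k+1}\}$, and $\|F-\lambda z\|_{S^k}<1$.

**(P2)** $\operatorname{Re}F>\lambda2^j$ and $|F'|<1$ on $Q_j^k$.

**(P3)** $\omega_F<\varphi_j$ on $N_j$.

**(P4)** For $|w|\le2L\cdot2^j$,
$$\sum_{z\in N_j^k,\ F(z)=w}\frac{\varphi_j(z)}{|F'(z)|}<\frac{2^{-j/2}}L.$$

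**(P5)** $\displaystyle\int_{N_j^k}\varphi_j\,|F'|\,(2^j+|F|)^{-5/4}\,dm<2000\cdot2^{j/4}$.

**(P6)** $\mathcal H^h_\infty(Z(F,G_j,N_j))<2^{-j}$.

**(P7)** The set $\{z\in Y_{k+1}:|F(z)|=100L\cdot2^{k+1}\}$ has length less than $0.01\cdot2^{k+1}$.

The map $F(z)=\lambda z$ is $0$-admissible, since the set in (P7) is empty.

**Lemma 4.** *Let $F$ be $k$-admissible.*

*(a) For every $R>0$, we have $W(R):=\int_{|w|\le R}\omega_F\,dm\le10R^{3/2}$.*

*(b) The set $K(F)$ of points whose orbit is bounded in $\mathbb C$ has zero length.*

*Proof.* (a) The first term of (1) contributes at most $5R^{3/2}$. This settles the case $R<L$, so let $R\ge L$. By change of variables, the second term contributes
$$\int_{\{L\langle z\rangle\le|F(z)|\le R\}}\omega_F\,|F'|\,dm.$$

On $S^k$ and on each $Q_j^k$ we have $|F'|\le2\lambda$, and $|F(z)|\le R$ implies $|z|\le2R/\lambda$. Together these sets contribute at most $2\lambda W(2R/\lambda)$.

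By (4), the set $N_j^k$ contributes only if $2^j\le3R/L$. By (P3) and (P5), these sets contribute at most
$$(2R)^{5/4}\sum_{2^j\le3R/L}2000\cdot2^{j/4}\le40000\,L^{-1/4}R^{3/2}\le R^{3/2}.$$

Thus $W(R)\le6R^{3/2}+2\lambda W(2R/\lambda)$. Since $20\lambda(2/\lambda)^{3/2}<4$, the claim follows by induction over the ranges $R<L(\lambda/2)^n$.

(b) We first show that for every $w\in\mathbb C$,
$$\sum_{z\to w\text{ short}}\frac{\omega_F(z)}{|F'(z)|}\le\frac12\langle w\rangle^{-1/2}.\tag{5}$$
There are three kinds of starting point.

- By (P2), no short step starts in $Q_j^k$.
- By (P1), $F$ is injective on $S^k$, and a short step starting there has $|z|<1$ and $|w|<L$. It contributes at most $1/(\lambda-1)\le L^{-1}\langle w\rangle^{-1/2}$.
- A short step starting in $N_j^k$ has $\langle w\rangle\le2L\cdot2^j$. By (P3) and (P4), these steps contribute at most
$$\sum_{2^j\ge\langle w\rangle/(2L)}\frac{2^{-j/2}}L\le5L^{-1/2}\langle w\rangle^{-1/2}.$$

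This proves (5).

Let $\sigma_l(w)$ be the total weight of the chains ending at $w$ with exactly $l$ short steps. Thus $\sigma_0=\omega_F$. Suppose that $\sigma_l\le2^{-l}\omega_F$. By (5), the chains ending at $w$ that have $l+1$ short steps and finish with a short step have total weight at most $2^{-l-1}\langle w\rangle^{-1/2}$. Appending long steps gives $\sigma_{l+1}\le2^{-l-1}\omega_F$. Hence *all* chains ending at $w$ have total weight at most $2\omega_F(w)$.

Since $|F(z)|\ge2|z|$ for $|z|\ge2^{k+1}$, the set $K=K(F)$ is compact and completely invariant. The orbit of any $w\in K$ has a first short step, starting at $z=F^n(w)$, say. By (1) and (5),
$$\omega_F(w)/|(F^n)'(w)|\le\omega_F(z)<\infty.$$
So $\omega_F$ is finite on $K$. By upper semicontinuity it is bounded there.

For functions on $K$ put $Tu(w)=\sum_{F(z)=w}u(z)/|F'(z)|$. We have shown that $\Pi=\sum_{n\ge0}T^n1$ satisfies $1\le\Pi\le C$ for some constant $C$. Then $T\Pi=\Pi-1\le(1-1/C)\Pi$, and so
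$$T^n1\le C(1-1/C)^n.\tag{6}$$

In particular, $|(F^q)'|\ge4$ on $K$ for some $q$. So there is $r>0$ such that, for every $w\in K$, all branches of $F^{-q}$ are defined on $D(w,2r)$ and have derivative at most $1/2$ in modulus there. Consequently all branches of $F^{-qn}$ are defined and univalent there.

Cover $K$ by finitely many discs $D(w_i,r)$ with $w_i\in K$. Their images under the branches of $F^{-qn}$ cover $K$. By Koebe's distortion theorem, the sum of their diameters is at most a constant times $\sum_iT^{qn}1(w_i)$. This tends to zero by (6). ∎

### The inductive step

We use Runge's theorem in the following form. If $X\subset\widehat{\mathbb C}$ is compact and its complement is connected and contains $p$, then every function holomorphic near $X$ is a uniform limit on $X$ of rational functions with no pole other than $p$.

**Proposition 5.** *Let $k\ge1$, let $F$ be $(k-1)$-admissible, and let $\varepsilon>0$. Then there are $t_k,\delta_k,\varphi_k$ and a $k$-admissible map $\widetilde F$ such that $|\widetilde F-F|<\varepsilon$ on $\mathbb C\setminus B_k$.*

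*Proof.* We choose, in this order, a circle, its thickness, a lemniscate, a constant, a Runge approximant and an exponent.

**Step 1: the circle.** Consider the circles $\{d_k=t\}$ contained in $Y_k$. Their radii fill an interval of length $0.1\cdot2^k$. We discard three sets of radii.

- Those with $\int_{d_k=t}\omega_F\,|dz|\ge400\cdot2^{k/2}$. By Lemma 4(a), $\int_{Y_k}\omega_F\,dm<20\cdot2^{3k/2}$, so these have measure at most $0.05\cdot2^k$.
- Those whose circle meets $\{|F|=100L\cdot2^k\}$. By (P7), these have measure less than $0.01\cdot2^k$.
- The finitely many whose circle contains a point with $\omega_F=\infty$.

Let $t=t_k$ be any remaining radius, and let $C_k=\{d_k=t\}$. The point $-2^k-t$ of $C_k$ lies in $S^{k-1}$, so $|F|>100L\cdot2^k$ there. By connectedness this holds on all of $C_k$.

The function $\omega_F$ is finite and upper semicontinuous on $C_k$. So we can choose a positive continuous $\varphi=\varphi_k$ on $\mathbb C$ with
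$$\omega_F<\varphi\ \text{ on }C_k,\qquad\int_{C_k}\varphi\,|dz|<400\cdot2^{k/2}.$$

**Step 2: the thickness.** Choose $\delta=\delta_k$ so small that
$$\omega_F<\varphi\ \text{ and }\ |F|>100L\cdot2^k\ \text{ on }N_k,\qquad\int_{N_k}\varphi|F'|\,dm<1,\tag{7}$$
and
$$\mathcal H^h_\infty(Z(F,G_k,N_k))<2^{-k}.\tag{8}$$
To see that (8) can be achieved, let $G=\overline D(0,0.8\cdot2^k)\supset G_k$. Then
$$Z(F,G,C_k)\subset K(F)\cup\bigcup_{n\ge0}F^{-n}(C_k).$$
By Lemma 4(b) this set has $\sigma$-finite length. Now apply Lemma 2 as $N_k$ decreases to $C_k$.

**Step 3: the lemniscate.** Put
$$p=-2^k-t+3\delta/4,\qquad X_\pm=\{d_k\ge t\pm\delta/2\}\cup\{\infty\}.$$
The complement of $X_-\cup Q_k$ is an annulus containing $p$. By Runge's theorem, there is a rational function $g$ with its only pole at $p$ that is as close as we like to $t/(z+2^k)$ on $X_-$ and to $0$ on $Q_k$. After multiplying $g$ by a constant close to $1$, we may assume that $\Gamma=\{|g|=1\}$ contains no critical point.

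For a close enough approximation, $|g|>1$ on $\partial X_-$, and $|g|<1$ on $X_+\cup Q_k$. Moreover $\Gamma_0=\Gamma\cap X_-$ is a Jordan curve that is $C^1$-close to $C_k$, so we may assume that
$$\int_{\Gamma_0}\varphi\,|dz|<400\cdot2^{k/2},\qquad\operatorname{length}\Gamma_0<4\cdot2^k.\tag{9}$$

Fix such a $g$. The set $E=\{|g|\le1\}$ is the disjoint union of the compact sets $E_0=E\cap X_-$ and $E_1=E\setminus X_-$. Put $\Gamma_1=\Gamma\cap E_1$. We have no estimate for the length of $\Gamma_1$, but it is finite and is now fixed.

**Step 4: the constant and the approximant.** Let $b>2\lambda2^k$ be a large real number, specified in Step 5. For small $\eta>0$, the set $\{|g|\le1+\eta\}$ misses $\partial X_-$. Its complement is connected, because by the maximum principle each complementary component contains the pole $p$. By (P1), the function $F-\lambda z$ is holomorphic near $X_-$.

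Apply Runge's theorem on $\{|g|\le1+\eta\}$ to the function equal to $F-\lambda z$ in $X_-$ and to $b-\lambda z$ elsewhere. We obtain a rational function $P$ such that:

- $P-\lambda z$ has no pole other than $p$;
- $P-F$ and its derivative are as small as we like on $E_0$;
- $P-b$ and its derivative are as small as we like on $E_1$.

By (7), we may therefore assume that
$$|P-b|<1\ \text{ on }E_1,\qquad|P|>100L\cdot2^k\ \text{ on }N_k\cap E,\qquad\int_{N_k\cap E}\varphi|P'|\,dm<2.$$
On $Y_{k+1}$ we have $|z|\ge2^k$. Hence $Y_{k+1}\subset S^{k-1}$, and $|F|\ge\lambda2^k-1$ there. With $R'=100L\cdot2^{k+1}$, we may thus also assume that
$$|P|>R'+\lambda2^{k-1}\quad\text{on }Y_{k+1}\cap E.$$

**Step 5: the new estimates.** Put $\widetilde F=P+g^\nu$. Below, $o_b(1)$ denotes a bound for an integral over $\Gamma_1$. It tends to zero as $b\to\infty$, uniformly over the functions $P$ allowed in Step 4.

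Apply Lemma 3(a) with $Y=N_k$ and $R=2L\cdot2^k$, and use (9). As $\nu\to\infty$, the sum in (P4) for $j=k$ has upper limit, uniformly in $w$, at most
$$\frac{400\cdot2^{k/2}}{2\pi\cdot98L\cdot2^k}+o_b(1)\le0.7\,\frac{2^{-k/2}}L+o_b(1).$$

Apply Lemma 3(b) with $Y=N_k$ and $a=2^k$. The integral in (P5) for $j=k$ has upper limit at most
$$2+1600\cdot2^{k/4}+o_b(1).$$

Apply Lemma 3(a) with $Y=Y_{k+1}$, $R=R'$, and the constant $1$ in place of $\varphi$. This gives
$$\limsup_{\nu\to\infty}\ \sup_{|w|\le R'}\ \sum_{z\in Y_{k+1},\ \widetilde F(z)=w}\frac1{|\widetilde F'(z)|}\le\frac4{\pi\lambda}+o_b(1).$$

Fix $b$ so large that these three bounds are less than $2^{-k/2}/L$, $2000\cdot2^{k/4}$ and $2/\lambda$, respectively. For any allowed $P$ and all large $\nu$, conditions (P4) and (P5) then hold for $j=k$. Integrating the last sum over $|w|=R'$ shows that the set in (P7) has length at most $4\pi R'/\lambda<0.01\cdot2^{k+1}$.

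Since $Q_k\subset E_1$ and $|g|<1$ on $Q_k$, condition (P2) holds for $j=k$ once $P$ is accurate enough and $\nu$ is large.

**Step 6: the remaining conditions.** On $X_+$, which is a neighbourhood of $\mathbb C\setminus B_k$, the difference
$$\widetilde F-F=(P-F)+g^\nu$$
is as small as we like if we first choose $P$ accurately and then choose $\nu$ large. Cauchy's estimates in the coordinate $1/(z+2^k)$ show that $\|\widetilde F-F\|_{\mathbb C\setminus B_k}$ is then small too. Also $d_{k+1}(p)=2^k-t+3\delta/4<0.35\cdot2^{k+1}$. This gives (P1) and the required bound $\varepsilon$.

It remains to check (P2), (P4) and (P5) for $j<k$, and (P3) and (P6) for $j\le k$. The map $F$ satisfies all of these, by hypothesis and by (7) and (8). They involve only its values near the compact sets
$$Q_j^k,\ N_j^k\quad(j<k),\qquad G_j\quad(j\le k),\qquad\overline D(0,2^{k+1}/L).$$
All of these lie in $\mathbb C\setminus B_k$. The conditions survive sufficiently small perturbations near these sets. This is clear for (P2) and (P5). It follows from Lemma 1 and compactness for (P3) and (P4), and from Lemma 2 for (P6). ∎

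## 4. Proof of Theorem A

### The limit function

Start with $f_0(z)=\lambda z$, and use Proposition 5 to obtain $k$-admissible maps $f_k$. By Lemma 2 there is $\varepsilon_j>0$ such that (P6), for the index $j$, holds for every continuous map within $\varepsilon_j$ of $f_j$ on $G_j$. We require
$$|f_k-f_{k-1}|<2^{-k}\min(1,\varepsilon_1,\dots,\varepsilon_{k-1})\quad\text{on }\mathbb C\setminus B_k.$$

The discs $B_k$ and the poles tend to infinity. So $f_k$ converges locally uniformly to an entire function $f$. With $S=S^\infty$ and $Z_j=Z(f,G_j,N_j)$, we have
$$\|f-\lambda z\|_S\le1,\qquad\operatorname{Re}f\ge\lambda2^j\ \text{ on }Q_j^\infty,\qquad\mathcal H^h_\infty(Z_j)<2^{-j}.\tag{10}$$

The function $f-\lambda z$ is bounded on the right half-plane. It is unbounded on the points $-0.7\cdot2^j\in Q_j^\infty$. Hence $f$ is transcendental.

On $H=\{\operatorname{Re}z>1\}\subset S$ we have $\operatorname{Re}f(z)\ge2\operatorname{Re}z$. So $H$ lies in an invariant Baker domain $U$. Put $\mathcal U=\bigcup_{n\ge0}f^{-n}(U)$. We shall prove that
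$$\mathcal H^h(\mathbb C\setminus\mathcal U)=0.\tag{11}$$

This implies the theorem. Indeed, $J(f)\subset\mathbb C\setminus\mathcal U$, so $\mathcal H^h(J(f))=0$, and $\dim_HJ(f)=1$ by Baker's lower bound. Also $\mathbb C\setminus\mathcal U$ has empty interior, so every Fatou component meets $\mathcal U$ and is eventually mapped into $U$. Finally, multiply connected components are wandering [Ba2]. So all Fatou components are simply connected, and $J(f)\cup\{\infty\}$ is connected.

### Orbits outside $\mathcal U$

Let
$$\Omega=\{z:|z|\ge1,\ f^n(z)\in S\text{ for all }n\ge0\}.$$
We claim that
$$\mathbb C\setminus\mathcal U\ \subset\ \limsup_{j\to\infty}Z_j\ \cup\ \bigcup_{n\ge0}f^{-n}(\Omega\setminus\mathcal U).\tag{12}$$
Let $z\notin\mathcal U$. By (10) its orbit avoids every $Q_j^\infty$, so it lies in $S\cup\bigcup_jN_j^\infty$. There are three cases.

*The orbit is bounded.* Then it lies in $G_j$ for all large $j$, so $z\in Z_j$ for all large $j$.

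*The orbit meets infinitely many of the sets $N_j^\infty$.* Then for infinitely many $j$ there is a time $n$ such that $f^n(z)\in N_j^\infty$ and all earlier points lie in $S\cup\bigcup_{i<j}N_i^\infty$. None of these earlier points lies in $B_j$.

Suppose one of them has modulus greater than $0.8\cdot2^j$. By (4) it lies in $S$, so its image has modulus greater than $2^{j+1}$. Repeating this up to time $n$ contradicts $f^n(z)\in N_j$. Hence all earlier points lie in $G_j$, and $z\in Z_j$.

*The orbit is unbounded and meets only finitely many of the sets $N_j^\infty$.* Then all its points of sufficiently large modulus lie in $S$, where $f$ increases the modulus. So some iterate of $z$ lies in $\Omega\setminus\mathcal U$.

This proves (12). By (10), the set $\limsup Z_j$ is $\mathcal H^h$-null. Preimages under $f$ of sets of $\sigma$-finite length have $\sigma$-finite length. So (11) follows from the next lemma.

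**Lemma 6.** *The set $\Omega\setminus\mathcal U$ has $\sigma$-finite length.*

*Proof.* By (10), the limit $\Phi(z)=\lim\lambda^{-n}f^n(z)$ exists for $z\in\Omega$. It is nonzero, because $|\Phi(z)-z|\le1/(\lambda-1)$. Since $|f^n(z)|\ge2^n$, the difference quotient bound in (10) gives
$$|\Phi(z)-\Phi(z')|\ge|z-z'|\prod_{n\ge0}\Big(1-\frac{2^{-n}}\lambda\Big)\ge\frac12|z-z'|\qquad(z,z'\in\Omega).$$
It therefore suffices to show that $\Phi(\Omega\setminus\mathcal U)$ has $\sigma$-finite length.

For $x\ge1$, the circle $|z|=e^x$ meets $\bigcup_jB_j$ in an arc $\{-e^{x+iy}:|y|<\theta(x)\}$. By the cosine rule,
$$\cos\theta(x)=\min_j\ \min\Big(1,\frac{s_j^2+1-\rho_j^2}{2s_j}\Big),\qquad s_j=\frac{e^x}{2^j},\quad\rho_j=\frac{t_j+\delta_j}{2^j}.$$
This is a minimum of uniformly Lipschitz functions of $x$. Choosing $j$ with $2/3\le s_j\le4/3$ shows that $0<\cos\theta(x)<0.99$. So $\theta$ is Lipschitz, and hence so is
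$$\Theta(x)=\limsup_{n\to\infty}\theta(x+n\log\lambda),\qquad x\in\mathbb R.$$

Let $z\in\Omega$, and write $\Phi(z)=-e^{x+iy}$ with $|y|\le\pi$. Since $f^n(z)\in S$ for all $n$, we have $|y|\ge\Theta(x)$.

Suppose that $|y|>\Theta(x)$. The arc
$$\{-e^{x+iy'}:|y|\le y'\le2\pi-|y|\}$$
contains both $\Phi(z)$ and $e^x$. It has a neighbourhood $V$ such that $\lambda^nV\subset S$ for all large $n$. Let $V'\Subset V\setminus\{0\}$ be a connected open neighbourhood of the arc.

Fix a large $n$, and let $w\in\lambda^nV'$. Induction on $l$, using (10), gives
$$|\lambda^{-l}f^l(w)-w|\le\sum_{i=1}^l\lambda^{-i}<1\quad\text{and}\quad f^l(w)\in\lambda^{n+l}V\subset S.$$
Thus the iterates tend to infinity uniformly on $\lambda^nV'$. This domain meets $H$, so it lies in $U$. For large $n$ it contains $f^n(z)$. Hence $z\in\mathcal U$.

It follows that $\Phi(\Omega\setminus\mathcal U)$ lies on the two locally rectifiable curves $x\mapsto-e^{x\pm i\Theta(x)}$. ∎

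This completes the proof of Theorem A.

## 5. Proof of Theorem B(1)

From now on, $f$ is any transcendental entire function without multiply connected Fatou components, and $J=J(f)$. Thus every Jordan curve that surrounds a point of $J$ meets $J$.

We use the *blowing-up property*. At most one point, called exceptional, has a finite backward orbit. If an open set $V$ meets $J$ and a compact set $X$ contains no exceptional point, then $f^n(V)\supset X$ for all large $n$. Since $J$ is perfect, it follows that for nonexceptional $a$,
$$\#\{z\in V:f^n(z)=a\}\to\infty\quad\text{as }n\to\infty.\tag{13}$$

Call a curve *piecewise analytic* if it is a finite concatenation of nonconstant paths that are real-analytic on closed intervals.

**Proposition 7.** *Every piecewise analytic Jordan curve that surrounds a point of $J$ meets $J$ in an uncountable set.*

*Proof.* For a compact set $X$ and an ordinal $\alpha$, let $X^{(\alpha)}$ be the $\alpha$-th Cantor–Bendixson derivative. This operation commutes with finite unions. If $X$ is countable and nonempty, its *rank* is the unique $\alpha$ for which $X^{(\alpha)}$ is finite and nonempty.

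Suppose the proposition is false. Among all counterexamples, choose $\gamma$ for which the rank $\alpha$ of $\gamma\cap J$ is least. Let $q$ be the number of points of $(\gamma\cap J)^{(\alpha)}$.

Choose a nonexceptional $a\in J$ outside the countable set $\bigcup_nf^n(\gamma\cap J)$. By complete invariance, $a\notin f^n(\gamma)$ for every $n$. By (13) and the argument principle, we can fix $n$ so that $f^n\circ\gamma$ winds more than $2q$ times around $a$.

The set $f^n(\gamma)$ is a finite connected plane graph. Indeed, near each point it consists of finitely many half-branches with convergent Puiseux expansions, and two such half-branches either coincide or locally meet only at that point.

Include among the vertices the images of the break points and critical points of the parametrisation $f^n\circ\gamma$, and add vertices so that no edge is a loop. Cut $\gamma$ at all preimages of vertices. This gives finitely many closed arcs, each mapped homeomorphically onto an edge.

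At most $2q$ of these arcs meet $(\gamma\cap J)^{(\alpha)}$. Call an edge *good* if it is the image of one of the other arcs, and *bad* otherwise. By complete invariance, $(e\cap J)^{(\alpha)}=\emptyset$ for each good edge $e$. At most $2q$ arcs are mapped onto bad edges.

Suppose that the face containing $a$ can be joined to the unbounded face by crossing only bad edges. A shortest such route crosses each edge at most once. At each crossing, the winding number changes by at most the number of arcs mapped onto that edge. So the winding number around $a$ is at most $2q$, a contradiction.

By planar duality, some cycle $\gamma'$ of good edges therefore surrounds $a$. It is a piecewise analytic Jordan curve. The set $\gamma'\cap J$ is countable and nonempty, and $(\gamma'\cap J)^{(\alpha)}=\emptyset$. This contradicts the minimality of $\alpha$. ∎

Now take $z_0\in J\cap V$. By Eilenberg's inequality [Ma, Theorem 7.7], a set of finite length meets almost every circle centred at $z_0$ in a finite set. So a set of $\sigma$-finite length meets almost every such circle in a countable set. By Proposition 7, every small circle centred at $z_0$ meets $J\cap V$ in an uncountable set. This proves Theorem B(1).

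## 6. Proof of Theorem B(2)

We write $\overline{\dim}_B$ for upper box dimension and $\mathbb D$ for the unit disc.

**Lemma 8.** *Let $E\subset\mathbb C$ be closed and nonempty. Let $v_n\ge0$ be locally Lipschitz subharmonic functions on $\mathbb C$ such that:*

- *$v_n=0$ on $\overline D(0,1/4)$;*
- *$\max_{|z|\le1/2}v_n\to\infty$;*
- *$|\nabla v_n(z)|\operatorname{dist}(z,E)\le C$ almost everywhere, with $C$ independent of $n$.*

*Then $\overline{\dim}_B(E\cap D(0,2))=2$.*

*Proof.* Fix an integer $q\ge1$. Constants below may depend on $q$ and $C$, but not on $n$.

Let $z_n$ maximise $(1-|z|)^qv_n(z)$ on $\overline{\mathbb D}$. Put $r_n=1-|z_n|$ and $b_n=v_n(z_n)$. For large $n$ we have $|z_n|>1/4$ and $r_n^qb_n\ge1$, and $b_n\to\infty$. Define
$$u_n(\zeta)=\frac1{b_n}\,v_n\Big(z_n+\frac{r_nz_n}{4|z_n|}\,\zeta\Big).$$
The choice of $z_n$ gives
$$u_n(0)=1,\qquad0\le u_n\le2^q\ \text{ on }D(0,2),\qquad u_n\le16/17\ \text{ on }D(-1/2,1/4).$$
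For the last inequality, note that the corresponding points $z$ satisfy $1-|z|\ge17r_n/16$.

By subharmonicity, the mean of $u_n$ over $\mathbb D$ is at least $1$. Poincaré's inequality therefore gives
$$\int_{\mathbb D}|\nabla u_n|\,dm\ge c_1>0.$$
Caccioppoli's inequality for nonnegative subharmonic functions gives
$$\int_{\mathbb D}|\nabla u_n|^2\,dm\le C_1\int_{D(0,2)}u_n^2\,dm\le C_2.$$
By Cauchy–Schwarz, $|\nabla u_n|\ge c_1/(2\pi)$ on a subset of $\mathbb D$ of area at least $c_1^2/(4C_2)$.

Scaling back, we have $|\nabla v_n|\ge c_2b_n$ on a subset of $\mathbb D$ of area at least $c_3r_n^2\ge c_3b_n^{-2/q}$. Almost every point of this subset is within distance $\eta_n=C/(c_2b_n)$ of $E$.

So $\eta_n\to0$, and the closed $\eta_n$-neighbourhood of $E\cap D(0,2)$ has area at least $c_4\eta_n^{2/q}$. Hence $\overline{\dim}_B(E\cap D(0,2))\ge2-2/q$. Let $q\to\infty$. ∎

Let $M^n$ denote the $n$-th iterate of $r\mapsto M(r,f)$. For large $r$ define the closed set
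$$A_r=\{z:|f^n(z)|\ge M^n(r)\text{ for all }n\ge0\}.$$
The fast escaping set is $A(f)=\bigcup_{l\ge0}f^{-l}(A_r)$. It is completely invariant and independent of $r$. We use three results of Rippon and Stallard [RS2, Theorems 1.1, 1.2(b) and §2]. For all large $r$:

- every component of $A_r$ is unbounded;
- if a simply connected Fatou component meets $A_r$, then its closure lies in $A_r$;
- $A_r$ contains a point of modulus at most $2r$.

Put $E_r=A_r\cap J$. For all large $r$,
$$E_r\text{ meets every circle }|w|=s\text{ with }s\ge2r.\tag{14}$$
Indeed, the circle meets $A_r$ at some point $w$, and it also meets $J$. If $w\notin J$, then the circle meets the boundary of the Fatou component containing $w$. That boundary lies in $E_r$.

By the maximum principle, $|f^n(z)|\ge M^n(r)$ implies $|f^l(z)|\ge M^l(r)$ for $l\le n$. Hence
$$f^{-n}(E_{M^n(r)})\subset E_r.\tag{15}$$

Fix a large $r$, a point $z_0\in E_r$, and $\rho>0$. Define
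$$\mu_n=\max_{|z-z_0|\le\rho/4}|f^n(z)|,\qquad v_n=\log^+\frac{|f^n|}{\mu_n}.$$
Then $\mu_n\ge M^n(r)\to\infty$. We check the three hypotheses of Lemma 8 with $E=E_r$, after rescaling $D(z_0,\rho)$ to $\mathbb D$.

*First hypothesis.* This holds by the definition of $\mu_n$.

*Second hypothesis.* Suppose it fails, and fix a nonexceptional point $a$. Then a subsequence of $(f^n-a)/\mu_n$ converges locally uniformly in $D(z_0,\rho/2)$. The limit has maximum modulus $1$ on $\overline D(z_0,\rho/4)$, so it is not identically zero. By Hurwitz's theorem, the number of zeros in that disc is bounded along the subsequence. This contradicts (13).

*Third hypothesis.* We have $\nabla v_n=0$ almost everywhere on $\{v_n=0\}$. So suppose that $v_n(z)>0$ and $d=\operatorname{dist}(z,E_r)>0$. Put $s=|f^n(z)|$, so that $s>M^n(r)$.

By (14) there are $w_1,w_2\in E_{M^n(r)}$ with $|w_1|=2s$ and $|w_2|=3s$. By (15), the function
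$$\frac{f^n-w_1}{w_2-w_1}$$
omits $0$ and $1$ on $D(z,d)$. Its modulus at $z$ is at most $3$. Landau's theorem bounds its derivative at $z$ by $C_0/d$, where $C_0$ is an absolute constant. Therefore
$$|\nabla v_n(z)|=\frac{|(f^n)'(z)|}s\le\frac{5C_0}d.$$

Lemma 8 now shows that every bounded relative neighbourhood of every point of $E_r$ has upper box dimension two.

Let $D$ be a disc that meets $E_r$ and whose closure contains no exceptional point, and put $X=\overline{E_r\cap D}$. Every nonempty relatively open subset of the compact set $X$ has upper box dimension two. By Baire's theorem this implies $\dim_PX=2$; see [Fa, Corollary 3.9].

Finally, $f^n(V)\supset X$ for some $n$. By complete invariance, $f^n(A(f)\cap J\cap V)\supset X$. Locally Lipschitz maps do not increase packing dimension, so $\dim_P(A(f)\cap J\cap V)=2$. This proves Theorem B(2). ∎
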